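\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\def\R{{\mathbb R}}
\def\P{{\mathbb P}}
\def\Z{{\mathbb Z}}
\def\S{{\mathbb S}}
\def\vol{\operatorname{vol}}

\begin{document}

\title[Skew configurations and spanning disks]{Volumes of skew configurations and spanning disks of polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Configurations of skew lines, polygonal links, hyperbolic volume, spanning disks, polynomial partitioning}

\begin{abstract}
We prove that the link defined by $n$ skew lines, and every polygonal link with $n$ edges, fits into a triangulation of the $3$-sphere with $n^{3/2+o(1)}$ tetrahedra. The exponent is optimal: some configurations of $n$ skew lines have volume at least $n^{3/2}$.

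We then show that an unknotted polygon with $n$ edges always bounds an embedded disk with $2^{n^{3/2+o(1)}}$ triangles, and that this many are sometimes needed. The exponent was previously known to lie between $1$ and $2$.
\end{abstract}

\maketitle

\section{Introduction}

A {\it skew configuration} is a finite set of pairwise disjoint and non-parallel lines in $\R^3$. Its preimage under the double covering $\S^3\to\R\P^3$ is a link of great circles, its {\it Temari model}.

Viro \cite{V} asked how such lines can be interlaced; see \cite{CP} and \cite{VV} for the theory that followed. One class is completely understood. A {\it spindle} is a configuration whose lines all meet an auxiliary line, and Bacher and Garber \cite{BG} classified spindles up to isotopy in terms of permutations. In this paper we determine how complicated an arbitrary configuration can be.

The {\it volume} $\vol(L)$ of a link $L$ is the total volume of the hyperbolic pieces of its complement. It equals $v_3$ times the simplicial volume, where $v_3$ is the volume of a regular ideal tetrahedron. It is therefore $O(t)$ if $L$ is a subcomplex of a triangulation of $\S^3$ with $t$ tetrahedra.

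A projection of $n$ lines, or of a polygonal link with $n$ edges, has $O(n^2)$ crossings. This gives triangulations with $O(n^2)$ tetrahedra, and we know of no better general bound in the literature. Our first two results identify the correct exponent.

\begin{thm}\label{upper}
There is a constant $c$ such that every polygonal link with $n$ edges, and the Temari model of every configuration of $n\geq2$ skew lines, is isotopic to a subcomplex of a triangulation of $\S^3$ with at most
$$n^{3/2}\,2^{c\sqrt{\log n}}$$
tetrahedra.
\end{thm}

\begin{thm}\label{lower}
For every large $n$ there is a configuration of $n$ skew lines whose Temari model has volume at least $n^{3/2}$.
\end{thm}

The Temari model of $n$ lines is isotopic to a polygonal link with at most $4n$ edges (see Section \ref{books}). Hence:

\begin{cor}\label{volcor}
The maximal volume of a configuration of $n$ skew lines is $n^{3/2+o(1)}$, and so is the maximal volume of a polygonal link with $n$ edges.
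\end{cor}

Thus a link of volume $V$ needs $V^{2/3-o(1)}$ edges. By Lackenby's volume estimate \cite{La}, a hyperbolic alternating link of twist number $\tau$ needs $\tau^{2/3-o(1)}$ edges. The classical bound of Negami \cite{Ne} is of the order of the square root of the crossing number. Spindles are far from extremal: their volume is $O(n\log n)$, see Remark \ref{spindles}.

Our third result concerns the unknot. Let $d(n)$ be the least integer such that every unknotted polygon in $\R^3$ with at most $n$ edges bounds an embedded disk triangulated by at most $d(n)$ flat triangles. Hass, Snoeyink and Thurston \cite{HST} proved $d(n)\geq2^{c_1n}$, and Hass, Lagarias and Thurston \cite{HLT} proved $d(n)\leq2^{c_2n^2}$. Neither exponent is the true one.

\begin{thm}\label{disks}
We have $\log d(n)=n^{3/2+o(1)}$.
\end{thm}

The lower bound is again a statement about skew lines. View $n$ lines as particles moving uniformly in a plane. We show that they can double the complexity of a curve $n^{3/2-o(1)}$ times in succession.

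\medskip

The proofs build on the following earlier ideas.

\begin{enumerate}
\item Aronov and Sharir \cite{AS} used Guth's polynomial partition \cite{Gu} to cut $n$ lines into about $n^{3/2}$ pieces admitting a depth order. We follow their recursion. A depth order alone does not control the topology, so we also keep its crossing number low, in the sense of Chazelle and Welzl \cite{CW}.

\item The cubic grid gives the lower bound $n^{3/2}$ for cutting depth cycles \cite{C+}, and periodic grids of rods have hyperbolic complements, see \cite{HP}. The difficulty in Theorem \ref{lower} is to keep this volume when finitely many rods are extended to entire projective lines. For other volume computations on great circle links, see Walsh \cite{Wa}.

\item Building an unknot from a braid followed by its inverse is the idea of \cite{HST}, where the braid has four strands. Our way of reusing each line many times is in the spirit of the long monotone paths in planar arrangements of \cite{B+}. It uses generalized arithmetic progressions of the kind found in \cite{LR}.
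\end{enumerate}

\medskip

The paper is arranged as follows.

Section \ref{orders} constructs depth orders for moving particles.

Section \ref{books} turns them into triangulations. This proves Theorem \ref{upper} and the upper bound in Theorem \ref{disks}.

Section \ref{grid} proves Theorem \ref{lower}.

Section \ref{relays} constructs skew lines which stretch curves quickly.

Section \ref{unknots} deduces the lower bound in Theorem \ref{disks}.

Section \ref{questions} lists some open questions.

\section{Depth orders}\label{orders}

We use coordinates $(t,x,y)$ and call $t$ the {\it time}. A line transverse to the planes $t=\hbox{const}$ is a {\it particle} moving with constant velocity in the $(x,y)$-plane. A set of particles is {\it generic} if the lines are disjoint, any two particles have the same $x$-coordinate at exactly one time, and these times are distinct for distinct pairs.

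Consider a linear order $\prec$ on the particles and a time $t$.

The order is {\it faithful} at time $t$ if two particles with the same $x$-coordinate are ordered by increasing $y$.

Given $\xi\in\R$, list the particles according to $\prec$, writing L for those with $x\leq\xi$ and R for the others. A {\it run} is a maximal block of equal letters. The {\it width} of $\prec$ at time $t$ is the maximal number of runs over all $\xi$.

Suppose that all $x$-coordinates are distinct at time $t$. A {\it simple move} shifts one particle $p$ in the order past a block of particles which all have smaller $x$ than $p$, or all have larger $x$ than $p$. Let $\delta_t(\prec,\prec')$ be the least number of simple moves turning $\prec$ into $\prec'$.

\begin{lem}\label{extract}
Let $\prec$ have width at most $s$, and let $E$ be a set of particles. At most $|E|(s+1)$ simple moves bring the particles of $E$ to the end of the list, sorted by increasing $x$, without changing the order of the others.
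\end{lem}

\begin{proof}
Send the particles of $E$ to the end one at a time, by increasing $x$. Each one passes a subsequence of the original list, which has at most $s$ runs relative to its own $x$-coordinate. It then passes the particles already sent, which form one run.
\end{proof}

\begin{defn}
A {\bf schedule} is a family $(\prec_t)_{t\in\R}$ of orders, locally constant outside a finite set of times, such that $\prec_t$ is faithful at time $t$ for every $t$. Its {\bf width} is the maximum over $t$ of the width of $\prec_t$ at time $t$. Its {\bf cost} is
$$\sum_t\big(\delta_{t^-}(\prec_{t^-},\prec_t)+\delta_{t^+}(\prec_t,\prec_{t^+})\big),$$
where $t^-$ and $t^+$ denote times just before and just after $t$.
\end{defn}

At most one pair of $x$-coordinates coincides at time $t$. The width of $\prec_t$ at the times $t^\pm$ therefore exceeds its width at time $t$ by at most $2$.

\begin{prop}\label{schedule}
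A generic set of $n\geq2$ particles has a schedule of width at most $n^{1/2}2^{O(\sqrt{\log n})}$ and cost at most $n^{3/2}2^{O(\sqrt{\log n})}$.
\end{prop}

We use two known facts.

The first is Guth's theorem \cite{Gu}. There is a constant $c_0$ such that for any $n$ lines and any $D\geq1$ there is a non-zero polynomial $P$ of degree at most $D$ for which $\{P\neq0\}$ has at most $c_0D^3$ components, each meeting at most $c_0n/D^2$ of the lines.

The second is the cylindrical decomposition adapted to $P$, see \cite[Chapters 5 and 11]{BPR}. The $t$-axis is cut into points and intervals. Over each of these, the $(t,x)$-plane is cut into graphs and bands. Over each resulting base cell, space is cut into the graphs of the at most $D$ real roots of $P$ in $y$ and the bands between them. The cylinder is left whole if $P$ vanishes identically on it. The cells are connected, $P$ has constant sign on each, and any line changes cell only $D^{O(1)}$ times.

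\begin{proof}[Proof of Proposition \ref{schedule}]
Fix $D$ with $D^2\geq2c_0$ and choose $P$ as above. By induction, the particles meeting a component $\Omega$ of $\{P\neq0\}$ have a schedule $\prec^\Omega_t$.

Define $\prec_t$ as follows. The cells meeting the plane at time $t$ are ordered first from left to right according to their base cells, and then from bottom to top. Sort the particles by their cells. Inside a cell contained in $\Omega$, use the restriction of $\prec_t^\Omega$. Inside a cell contained in $\{P=0\}$, sort by $x$ and then by $y$. Two particles with the same $x$-coordinate lie over the same base cell, so $\prec_t$ is faithful.

{\it Width.} Let $s'\geq1$ bound the widths of the schedules $\prec^\Omega$. Given $\xi$, only the cells over the base cell containing $(t,\xi)$ can contribute both letters. They are preceded by letters L and followed by letters R. At most $D+1$ of them are bands with $P\neq0$, and each of the others contributes at most two runs. The width is thus at most
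\begin{equation}\label{width}
s=(D+1)s'+2D+2\leq6Ds'.
\end{equation}

{\it Cost.} We compare $\prec_{t^-}$ with $\prec_t$; the comparison with $\prec_{t^+}$ is the same. Let $E$ be the set of particles which change cell between $t^-$ and $t$. Apply Lemma \ref{extract} to $E$ in both orders. This takes at most $2|E|(s+3)$ simple moves. The two resulting orders differ only inside cells.

They agree inside a cell of $\{P=0\}$. Indeed, they could differ there only on two particles having the same $x$ at time $t$. In a graph these particles would collide. In a whole cylinder the base cell has empty interior, so they would have the same $x$ at time $t^-$ as well.

A simple move for $\prec^\Omega$ affects only the cell containing the moving particle, and restricts there to a simple move or to nothing. Hence all cells in $\Omega$ together need at most $\delta_{t^-}(\prec^\Omega_{t^-},\prec^\Omega_t)$ moves. Summing over $t$ gives
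\begin{equation}\label{cost}
\hbox{cost}(\prec)\leq\sum_\Omega\hbox{cost}(\prec^\Omega)+D^{O(1)}ns.
\end{equation}

Let $k$ be minimal with $n(c_0/D^2)^k<1$. At depth $j\leq k$ the recursion has at most $(c_0D^3)^j$ subproblems. Each has at most $n(c_0/D^2)^j$ particles and, by \eqref{width}, width at most $(6D)^{k-j}$. By \eqref{cost}, the total cost is at most $2^{O(k)}D^{O(1)}nD^k$. Minimality of $k$ gives $D^k\leq2^{O(k)}D\sqrt n$. Taking $D$ of order $2^{\sqrt{\log n}}$, we have $k=O(\sqrt{\log n})$, and both bounds follow.
\end{proof}

\section{Book links}\label{books}

We work in coordinates $(t,x,h)$ and call $h$ the {\it height}.

\begin{defn}
Let $N\geq2$ and $\ell=\lceil\log_2N\rceil$. A {\bf book link of size $N$} consists of $N$ posts joined by $N$ staples. The {\bf posts} are segments parallel to the $t$-axis in the plane $x=0$, at the heights $\frac12,\frac32,\dots,N-\frac12$. The {\bf staples} lie at distinct times. Each is a path
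$$(0,h)\to(\pm(\ell+\tfrac12),h)\to(\pm(\ell+\tfrac12),h')\to(0,h')$$
in the $(x,h)$-plane, with the same sign used twice.
\end{defn}

\begin{lem}\label{book}
A book link of size $N$ is a subcomplex in the interior of a linear triangulation of a box with $O(N\log N)$ tetrahedra.
\end{lem}

\begin{proof}
Tile a rectangle in the $(x,h)$-plane by the rectangles
$$[j,j+1]\times[2^ji,2^j(i+1)],\qquad0\leq j\leq\ell,\quad0\leq i<2^{\ell-j},$$
and their mirror images in $x=0$. Take the positions of the posts as additional vertices. There are $O(N)$ tiles, each with boundedly many vertices, and a staple crosses at most $2\ell+2$ of them.

Multiply the tiling by a long time interval. At the time of each staple, cut the prisms over the tiles it crosses. Subdivide each cut into boundedly many convex faces so that the staple runs along edges. Each cut creates a bounded number of cells.

We obtain $O(N\ell)$ convex cells with subdivided boundaries, and every edge lies in a bounded number of faces. The barycentric subdivision has $O(N\ell)$ tetrahedra.
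\end{proof}

For Theorem \ref{disks} we must also control the homeomorphism to this model. Two polygonal links are {\it $q$-equivalent} if one is sent to the other by an orientation-preserving homeomorphism between boxes which is linear on each simplex of a triangulation with at most $q$ simplices.

\begin{lem}\label{tame}
Two polygonal links with at most $e$ edges are $e^{O(1)}$-equivalent in each of the following cases.
\begin{enumerate}
\item[(i)] One is a sufficiently small perturbation of the other.
\item[(ii)] They have the same generic projection along a coordinate axis, with the same crossing data.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), triangulate a box with $e^{O(1)}$ simplices so that the first link is a subcomplex, and move the vertices slightly.

For (ii), triangulate a rectangle with $O(e^2)$ triangles so that the projection, including the images of all vertices of both links, is a subcomplex. Take the prisms over these triangles, and subdivide their walls along either link. The two resulting decompositions into convex cells are combinatorially isomorphic. So are their barycentric subdivisions.
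\end{proof}

\begin{prop}\label{tobook}
A polygonal link $K$ with $n$ edges is $n^{O(1)}$-equivalent to a book link of size at most $n^{3/2}2^{O(\sqrt{\log n})}$.
\end{prop}

\begin{proof}
Perturb $K$ into general position. Extend its edges to lines, and shift the lines very slightly in the $y$-direction to separate adjacent ones. We get a generic set of particles. Take a schedule from Proposition \ref{schedule}, of width $s$ and cost $T$. Perform its simple moves during short disjoint time intervals on which all $x$-coordinates are distinct, just before or just after the times at which the order changes.

Give each particle a height, so that the heights represent the current order. The height stays constant except during a simple move of this particle, when it runs along a steep {\it ramp} to a value never used before. This defines a height function on every edge of $K$.

At a vertex of $K$, the two edges have different heights. Reconcile them by a ramp on a very short terminal piece of one edge. The particles passed by this ramp form at most $s$ runs. Break it into at most $s$ ramps, separated by short pieces at new constant heights, so that each ramp passes a single run.

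Replace the coordinate $y$ by the height. By faithfulness, the resulting link $K_1$ has the same diagram as $K$ in the $(t,x)$-plane.

Now project $K_1$ along the $x$-axis. Its diagram consists of pieces at distinct constant heights, joined by $N\leq T+ns$ ramps. Each ramp passes entirely in front of or entirely behind the pieces it crosses. We may choose the constant heights to be $\frac12,\dots,N-\frac12$, since only their order matters, and the ramps to be arbitrarily steep. This is then also the diagram of a small perturbation of a book link of size $N$.

The proposition follows from four applications of Lemma \ref{tame}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
For polygonal links, combine Proposition \ref{tobook} with Lemma \ref{book} and add a cone over the boundary of the box.

A Temari model is cut out of $\S^3$ by $n$ planes through the origin of $\R^4$. Choose a $4$-simplex around the origin with one facet so small and so distant that it misses these planes. Each plane meets the other four facets in a polygon with at most four edges. A Schlegel projection turns these polygons into a polygonal link in $\R^3$ with at most $4n$ edges.
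\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{disks}]
Suppose that an unknot is a subcomplex in the interior of a linear triangulation of a convex polytope with $t$ tetrahedra. Then it bounds an embedded disk in the polytope with $2^{O(t)}$ triangles. This is the normal surface estimate used in \cite{HLT} with $t=O(n^2)$; see also \cite{HL}.

Apply it to the book link given by Proposition \ref{tobook}, with the triangulation of Lemma \ref{book}. Pulling the disk back multiplies the number of triangles by $n^{O(1)}$.
\end{proof}

\begin{rem}\label{spindles}
The Temari model of a spindle with $n$ lines consists of $2n$ arcs lying in distinct half-spheres bounded by the axis. It thus has a grid diagram of size $2n$, which is a book link with all staples on one side. Its volume is $O(n\log n)$ by Lemma \ref{book}. A bound of the same order for petal knots is due to Adams and Kehne \cite{AK}.
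\end{rem}

\section{Skew configurations of large volume}\label{grid}

We write $\|M\|$ for the simplicial volume of a compact $3$-manifold with toral boundary. It is multiplicative under coverings and does not increase under Dehn filling. It is subadditive under gluing along tori, and additive over the geometric pieces; see \cite{Gr}, \cite{So} and \cite[Chapter 6]{Th}.

\begin{lem}\label{pants}
Let $M$ be compact, orientable and irreducible, with incompressible toral boundary. Let $W$ be a component of $M$ cut along a family $\mathcal P$ of disjoint, properly embedded, incompressible pairs of pants. Then the double $DW$ of $W$ along these pants satisfies $\|DW\|\leq2\|M\|$.
\end{lem}

\begin{proof}
Isotope the tori of the geometric decomposition so that they meet $\mathcal P$ minimally. The intersection curves are essential in the tori and boundary-parallel in the pants. Each geometric piece $Z$ thus meets $\mathcal P$ in incompressible pants and annuli. Doubling the parts of the tori lying in $W$ cuts $DW$, along tori, into the doubles of the components of the sets $Z\cap W$.

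If $Z$ is hyperbolic, the annuli are boundary-parallel and the pants are isotopic to totally geodesic surfaces \cite{Ad}. The corresponding doubles have total simplicial volume at most $2\|Z\|$.

If $Z$ is Seifert fibered, the pants and annuli are horizontal, vertical or boundary-parallel. The corresponding doubles are graph manifolds and contribute $0$. Subadditivity finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
Write the points of $\S^3$ as $(\cos\theta\,e^{i\alpha},\sin\theta\,e^{i\beta})$. For $0<\theta<\pi/2$, the level set of $\theta$ in $\R\P^3$ is a torus with coordinates $u=\alpha-\beta$ and $v=\alpha+\beta$ modulo $2\pi$. On each such torus, the circles $u=\hbox{const}$ and $v=\hbox{const}$ are projective lines.

A line joining a point of $\theta=0$ to a point of $\theta=\pi/2$ is called {\it vertical}. It meets all level tori in the same two points $(u,v)$ and $(u+\pi,v+\pi)$.

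Let $m$ be even. Choose levels $0<\theta_0<\dots<\theta_m<\pi/2$ and take the following lines.
\begin{enumerate}
\item The $m^2/2$ vertical lines through the points of $\frac{2\pi}m\Z^2$, slightly perturbed as vertical lines. We can make them disjoint and give their $m^2$ points distinct $u$-coordinates.
\item At each even level, the $m$ circles $u\in\frac{2\pi}m(\Z+\frac12)$. At each odd level, the $m$ circles $v\in\frac{2\pi}m(\Z+\frac12)$.
\item At each of the levels $\theta_0$ and $\theta_m$, another $m(m-1)$ circles $u=\hbox{const}$, placed so that the annulus between any two consecutive circles is pierced exactly once by the vertical lines.
\end{enumerate}
These are $\frac72m^2-m$ disjoint lines. They form a skew configuration in a generic affine chart.

Let $M$ be their exterior in $\R\P^3$. The planes through one of the lines fiber $M$ over the circle, so $M$ is irreducible with incompressible boundary. By (3), the tori at the levels $\theta_0$ and $\theta_m$ meet $M$ in pairs of pants. Each boundary curve of these pants is a meridian of a line or runs once along a line. It links some line non-trivially, so the pants are incompressible.

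Let $W$ be the part of $M$ between these two levels. Then $DW$ is the exterior of a family of straight circles in a $3$-torus. Fill in the circles of type (3) and undo the perturbation in (1). There remain $m^2$ vertical circles and $2m$ alternating layers of $m$ horizontal circles each.

The resulting manifold is an $m^3$-fold covering of the exterior of three disjoint circles in the $3$-torus, one in each coordinate direction. The latter is the exterior of the Borromean rings, whose volume exceeds $7.32$. By Lemma \ref{pants}, the Temari model has volume
$$2v_3\|M\|\geq v_3\|DW\|\geq7.32\,m^3.$$

Given $n$, take the largest even $m$ with $\frac72m^2\leq n$. Adding further lines does not decrease the volume. Since $7.32>(7/2)^{3/2}$, the theorem follows.
\end{proof}

\section{Relays}\label{relays}

In this section particles are allowed to collide, unless stated otherwise. Distinct particles are distinct lines.

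\subsection{Frames}

A {\it frame} consists of four particles and a closed time interval, its {\it life}. Throughout its life the four particles are the vertices of a strictly convex quadrilateral containing no other particle, even on its boundary. Two opposite sides are distinguished as {\it gates}, and the other two are {\it rails}.

A frame $Q'$ {\it crosses} a frame $Q$ at a given time if both are alive and each gate of $Q'$ meets both rails of $Q$ transversally.

\begin{defn}
A {\bf relay of length $N$} is a finite set of particles with frames
$$S_0,\ A_1,B_1,\ C_1,\ S_1,\ A_2,B_2,\ C_2,\ \dots,\ C_N,\ S_N$$
satisfying the following conditions for every $i$.
\begin{enumerate}
\item The frames $A_i$ and $B_i$ begin their lives when $S_{i-1}$ ends its life, and both cross it.
\item They end their lives together and are then disjoint. At that time $C_i$ begins and crosses both.
\item When $C_i$ ends, $S_i$ begins and crosses it.
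\end{enumerate}
Moreover, $S_0$ lives from time $-\infty$ and $S_N$ lives until time $+\infty$. Both are translates of $[-1,1]^2$ with gates parallel to the $y$-axis. Their velocities, the {\bf entry} and {\bf exit velocity}, are shared by no other particles.
\end{defn}

A particle may serve in many frames. This is what allows $N$ to be much larger than the number of particles.

Suppose that no collisions occur during some time interval. Let $\Sigma_t$ be the plane at time $t$, completed to a sphere and punctured at the particles. The motion carries isotopy classes of simple closed curves from one surface $\Sigma_t$ to another.

Fix such a class $\gamma$. Given a frame $Q$, put $\gamma$ in minimal position with the sides of $Q$. Let $w(Q)$ be the number of arcs of $\gamma\cap Q$ which join the two gates. This number is constant during the life of $Q$.

\begin{lem}\label{doubling}
If a relay has no collisions between the end of $S_0$ and the beginning of $S_N$, then $w(S_N)\geq2^Nw(S_0)$ for every $\gamma$.
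\end{lem}

\begin{proof}
At a time of crossing, the sides of the frames involved are straight segments, so they are pairwise in minimal position. We can therefore put $\gamma$ in minimal position with all of them at once.

If $Q'$ crosses $Q$, every arc joining the gates of $Q$ contains an arc in $Q\cap Q'$ joining the gates of $Q'$. Hence $w(A_i)$ and $w(B_i)$ are at least $w(S_{i-1})$. Since $A_i$ and $B_i$ are disjoint, $w(S_i)\geq w(C_i)\geq w(A_i)+w(B_i)$.
\end{proof}

\subsection{A relay of length one}

Call a vector $(a,b)$ {\it steep} if $|b|>|a|$.

\begin{lem}\label{turn}
If $v-v'$ is steep, there is a relay of length $1$ with $20$ particles, entry velocity $v$ and exit velocity $v'$. The velocities of its twelve other particles may be chosen freely in some non-empty open set.
\end{lem}

\begin{proof}
Choose constants $1\ll H\ll X\ll1/\varepsilon\ll1/\delta$. We begin with two squares at rest, $S_0=[-1,1]^2$ and $S_1=S_0+(X,0)$. During $0\leq t\leq1$, move
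\begin{align*}
A&\ \hbox{ from }\ [-0.6,-0.4]\times[-2,H]\ \hbox{ to }\ [2,5]\times[H-\varepsilon,H],\\
B&\ \hbox{ from }\ [0.4,0.6]\times[-H,2]\ \hbox{ to }\ [2,5]\times[-H,-H+\varepsilon].
\end{align*}
During $1\leq t\leq1+\delta$, move
$$C\ \hbox{ from }\ [3,4]\times[-H-\varepsilon,H+\varepsilon]\ \hbox{ to }\ [3,X+2]\times[-\tfrac12,\tfrac12].$$
All corners move uniformly for all $t\in\R$, and all gates are parallel to the $y$-axis. The required crossings hold. We check that no frame contains another particle.

For $t\leq0$, all corners of $A$, $B$ and $C$ have $|y|\geq2$, so they avoid $S_0$.

For $0\leq t\leq1$, the corners of $C$ have $|y|>H$. Until time $5/H$, the $x$-ranges of $A$ and $B$ are disjoint and contained in $(-1,1)$. Afterwards $A$ lies in $y>2$ and $B$ lies in $y<-2$.

For $1\leq t\leq1+\delta$, the corners of $A$ and $B$ move by less than $\varepsilon$. When the right side of $C$ reaches $x=4.5$, the frame $C$ already lies in $|y|<H-2\varepsilon$, because $H/X\gg\varepsilon$. When it reaches $x=X-1$, the frame lies in $|y|<1$, because $X\gg H$.

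For $t\geq1+\delta$, the corners of $A$ and $B$ have $|y|\geq H-\varepsilon$, and those of $C$ have $x=3$ or $x\geq X+2$. They avoid $S_1$.

The twelve moving particles have non-zero velocities. All these conditions therefore survive small changes of the velocities. Give $S_0$ and $S_1$ the velocities $\kappa v$ and $\kappa v'$, with $\kappa>0$ small. The two squares never meet, since $v-v'$ is steep. Rescaling time finishes the proof.
\end{proof}

\subsection{Translates which share their lines}

\begin{lem}\label{projections}
Let $k\geq1$ and $\eta>0$. There is a constant $c$ with the following property. Given $k$ velocities with algebraically independent coordinates and a number $M\geq c$, there is a set $V\subset\R^3$ such that
\begin{enumerate}
\item[(i)] $M/c\leq|V|\leq M$, and the points of $V$ have distinct times;
\item[(ii)] for each of the $k$ velocities, $V$ is covered by at most $M^{2/3+\eta}$ lines of that velocity.
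\end{enumerate}
\end{lem}

\begin{proof}
Choose a basis $e_1,e_2,e_3$ of $\R^3$ whose entries are algebraically independent over the field generated by the velocities. In this basis the $k$ directions are proportional to vectors $(1,\xi_{2j-1},\xi_{2j})$. The $2k$ numbers $\xi_i$, together with the entries of the basis, are again algebraically independent.

Let $F\subset\R$ be the set of polynomials in the $\xi_i$ of degree less than $d$ in each variable, with coefficients in $\{1,\dots,a\}$. Put $V=Fe_1+Fe_2+Fe_3$. By independence, $V$ has $a^{3d^{2k}}$ points, and their times are distinct.

Projection along the $j$-th direction sends $(f_1,f_2,f_3)$ to
$$(f_2-\xi_{2j-1}f_1,\ f_3-\xi_{2j}f_1).$$
It takes at most $(2a+1)^{2(d+1)^{2k}}$ values. First choose $d$ large in terms of $k$ and $\eta$. Then choose $a$ maximal with $|V|\leq M$.
\end{proof}

\begin{lem}\label{compose}
Let $R$ be a relay of length $N$, and let $V$ be a set of $m$ points with distinct times. There is a relay of length at least $mN$ which consists of the particles of the translates $R+\lambda p$, $p\in V$, for some $\lambda>0$, and of at most $80m$ further particles.

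It has at most $77$ new velocities. Their coordinates can be taken algebraically independent over the field generated by the old ones.
\end{lem}

\begin{proof}
We first draw a path through $V$. We then enlarge it and place a relay at each of its vertices.

{\it The path.} Let $v$ and $v'$ be the entry and exit velocities of $R$. List the points of $V$ as $p_1,\dots,p_m$ by increasing time. Call a line {\it old} if it passes through a point of $V$ and has one of the velocities of $R$. Put
$$p_i^-=p_i-\tau(1,v),\qquad p_i^+=p_i+\tau(1,v').$$
Take $\tau>0$ so small that $p_i^+$ is earlier than $p_{i+1}^-$, and that every old line meeting $[p_i^-,p_i]$ or $[p_i,p_i^+]$ passes through $p_i$.

Choose velocities $u_0,u_2,u_4$ near $\rho(0,3)$, a velocity $u_1$ near $\rho(-1,-3)$, and a velocity $u_3$ near $\rho(1,-3)$. Take their coordinates algebraically independent over all earlier data. For large $\rho$, the velocity of each segment $[p_i^+,p_{i+1}^-]$ lies inside the triangle $u_1u_2u_3$. We can therefore go forward in time from $p_i^+$ to $p_{i+1}^-$ along three edges with velocities $u_1,u_2,u_3$. Denote the lines of these edges by $\ell_1^i,\ell_2^i,\ell_3^i$.

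Add the short edges $[p_i^-,p_i]$ and $[p_i,p_i^+]$, a ray of velocity $u_0$ ending at $p_1^-$, and a ray of velocity $u_4$ starting at $p_m^+$. We obtain a polygonal path $\Gamma$, monotone in time.

Assign $R$ to each vertex $p_i$. At each of the other $4m-2$ vertices the velocity changes by a steep vector, and we assign a relay from Lemma \ref{turn}. There are only six kinds of turn, so six such relays suffice. Choose their $72$ free velocities algebraically independent over all earlier data.

{\it Incidences.} Through each vertex of $\Gamma$, draw the lines having the velocities of its relay. We claim that they meet $\Gamma$ only as prescribed. A line with one of the $72$ free velocities meets $\Gamma$ only at its own vertex. A line with a velocity $u_j$ meets $\Gamma$ only in its own edge. An old line meets $\Gamma$ only in points of $V$ and in short edges which it contains.

The first assertion holds by genericity. For the other two, observe that each of $\ell_1^i$, $\ell_3^i$ and the lines of the two rays passes in a generic direction through a point $p_j^\pm$ chosen beforehand. These lines are therefore disjoint from each other, and they meet old lines only at those points. Genericity of $u_0$ and $u_4$ also keeps the lines of the rays away from every $\ell_2^i$.

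It remains to consider $\ell_2^i$. It lies in the plane through $p_i^+$ spanned by $(1,u_1)$ and $(1,u_2)$. This plane contains no $\ell_1^j$ with $j\neq i$, and is parallel to all of them. So $\ell_2^i$ misses these lines, and likewise it misses $\ell_3^j$ for $j\neq i$. In particular it differs from the parallel lines $\ell_2^j$. Finally, an old line meets this plane in a point independent of $u_3$, whereas $\ell_2^i$ moves in the plane as $u_3$ varies. So $\ell_2^i$ misses the old lines. This proves the claim.

{\it Assembly.} Dilate $\Gamma$ by a large factor $\lambda$, and place the copy $R+\lambda p_i$ at each vertex $\lambda p_i$. Place the relays of the vertices $p_i^\pm$ so that they share the entry or exit square of this copy.

The relays at the two ends of the edge on $\ell_2^i$ can slide along the squares of velocities $u_1$ and $u_3$. Since $(1,u_1),(1,u_2),(1,u_3)$ are linearly independent, we can slide them until their squares of velocity $u_2$ coincide. Every relay is now at a distance from its vertex which is bounded independently of $\lambda$. Consecutive relays share a square, whose life we restrict to the interval between them.

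It remains to check that frames contain no other particles. Each particle stays at bounded distance from one of the dilated lines considered above. For large $\lambda$, it can approach a vertex or an edge only if that line meets it.

If an old line contains $p_i$ and $p_j$, the particles of $R+\lambda p_i$ with this velocity are exactly those of $R+\lambda p_j$. If a line contains an edge, the particles concerned are the four corners of the square shared along that edge, because entry and exit velocities are used by no other particles of a relay.

Hence a particle which approaches a vertex belongs to the relay at that vertex. A particle which approaches an edge belongs to the relay at one of its ends. In both cases it avoids the frames there, unless it is one of their corners. The new entry and exit velocities $u_0$ and $u_4$ are each used by only four particles. We have obtained a relay.
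\end{proof}

\begin{prop}\label{long}
For every $\varepsilon>0$ and every large $n$, there is a relay with at most $n$ particles and length at least $n^{3/2-\varepsilon}$.
\end{prop}

\begin{proof}
Call $\alpha$ {\it attainable} if for every $\eta>0$ there is a number $k$ such that the following holds for all large $n$. Some relay with at most $n$ particles has length at least $n^{\alpha-\eta}$ and at most $k$ distinct velocities, whose coordinates are algebraically independent. By Lemma \ref{turn}, $0$ is attainable.

Suppose that $\alpha\leq3/2$ is attainable. Take such a relay $R$ with at most $n^{1/3-2\eta}$ particles. Apply Lemma \ref{projections} to its velocities with $M=n/100$, and then apply Lemma \ref{compose}.

Each particle of $R$ has at most $n^{2/3+\eta}$ distinct translates. The new relay thus has at most $n^{1-\eta}+0.8n\leq n$ particles. Its number of velocities is at most $k+77$, independently of $n$. Its length is at least
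$$\frac n{100c}\;n^{(1/3-2\eta)(\alpha-\eta)}\geq n^{1+\alpha/3-O(\eta)}.$$
Hence $1+\alpha/3$ is attainable. The iterates of $\alpha\mapsto1+\alpha/3$ converge to $3/2$.
\end{proof}

\section{Unknots with large spanning disks}\label{unknots}

Take a relay of length $N\geq n^{3/2-\varepsilon}$ from Proposition \ref{long}. Keep only a bounded time interval, from the end of $S_0$ to the beginning of $S_N$. A small perturbation preserves all frames and crossings and makes the lines skew. Adding distant particles, we may assume that there are $2k$ of them, with $3\leq k\leq n$.

\subsection{The polygon}

Start with $2k$ points at the vertices of two concentric homothetic regular $k$-gons, of radii $1$ and $3$. The $k$ radial segments cut the annulus between them into trapezoids $Q_1,\dots,Q_k$. We take the radial sides of $Q_1$ as its gates. Move the points in three stages, from time $0$ to time $T$.

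\begin{enumerate}
\item Turn the inner polygon three times around its centre, using twelve linear interpolations between quarter turns.
\item Shrink $Q_1$ inside itself to a small quadrilateral similar to $S_0$, keeping it convex. Place the relay so that this quadrilateral is $S_0$. Move the other points, one at a time and without entering $S_0$, to the initial positions of the other particles.
\item Run the relay.
\end{enumerate}

Each point needs only a bounded number of segments. Keep all points at rest from time $T$ to time $T+1$, and then run the whole motion backwards.

Close up this braid as follows. At the initial end, use the radial segments, pushed slightly into the past. At the final end, use the diagonals joining the $j$-th outer vertex to the $(j+1)$-st inner vertex, pushed slightly into the future.

We obtain a polygon $K$ with $O(n)$ edges. The two halves of the braid cancel, and the radial segments and diagonals form a simple closed plane curve. So $K$ is an unknot.

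\subsection{Curves which bound on one side}

Fix a time between $T$ and $T+1$. Let $\Sigma$ be the corresponding punctured sphere, and let $g\subset\Sigma$ be a gate of $S_N$. The sphere splits $\S^3\setminus K$ into two {\it sides}.

\begin{lem}\label{meridian}
Let $\gamma$ be a simple closed curve which is not null-homotopic in $\Sigma$, but is null-homotopic in one of the two sides. Then $\gamma$ meets $g$ at least $2^N$ times.
\end{lem}

\begin{proof}
Carry $\gamma$ along the braid to the end of that side. There $K$ is closed up by $k$ arcs, lying over $k$ segments across the annulus which we call {\it shadows}. The fundamental group of the side is free, with one generator for each shadow. The class of $\gamma$ is the word recording its signed crossings with the shadows.

The shadows and the edges of the two $k$-gons cut the sphere into an inner disk, an outer disk, and quadrilaterals $F_1,\dots,F_k$. Put $\gamma$ in minimal position with all these edges.

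We claim that $\gamma$ crosses some $F_j$ directly from the inner disk to the outer disk. Suppose not. Then every visit to a quadrilateral begins or ends on a shadow, so the word is non-empty. After entering $F_j$ through a shadow, the curve has two possibilities. It may leave through the other shadow. Or it may pass through one of the two disks into some $F_l$ with $l\neq j$, and leave $F_l$ through a shadow. In neither case does the next letter cancel the previous one. The word is thus cyclically reduced and non-empty, a contradiction.

Lift this crossing to the universal cover of the punctured sphere. There the annulus lifts to a strip, and a lift of $\gamma$ crosses the strip from an inner edge to an outer edge which are at most one step apart.

Stage (1) acts as the third power of a Dehn twist along the annulus. Afterwards these two edges are three turns apart, up to one step. Both gates of some lift of $Q_1$ separate them. Hence $w(Q_1)\geq1$ at the end of stage (1).

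Stage (2) preserves this number, and Lemma \ref{doubling} gives $w(S_N)\geq2^N$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{disks}]
Let $\Delta$ be an embedded disk with $q$ triangles bounded by $K$. Choose the time of $\Sigma$ generically. Then $\Delta\cap\Sigma$ is a union of circles and of arcs joining distinct punctures, made of at most $q$ segments in total. After bending $g$ slightly, it meets these segments transversally in at most $2q$ points.

Suppose first that some circle is not null-homotopic in $\Sigma$. Choose one, $\gamma$, which is innermost in $\Delta$ among such circles. The subdisk it bounds meets $\Sigma$ elsewhere only in circles which are null-homotopic in $\Sigma$. Replacing the disks inside these circles by null-homotopies in $\Sigma$ shows that $\gamma$ is null-homotopic in one side. Lemma \ref{meridian} gives $2q\geq2^N$.

Otherwise, choose an arc which is outermost in $\Delta$. Let $\gamma$ be the boundary of a thin neighbourhood of this arc in the sphere. It encloses two of at least six punctures, so it is not null-homotopic in $\Sigma$. It bounds a disk disjoint from $K$, which runs along both faces of the outermost subdisk. This disk meets $\Sigma$ elsewhere only in null-homotopic circles. So $\gamma$ is again null-homotopic in one side, and Lemma \ref{meridian} gives $4q+2\geq2^N$.

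Thus a polygon with $O(n)$ edges needs at least $2^{N-3}$ triangles, where $N\geq n^{3/2-\varepsilon}$ and $\varepsilon>0$ is arbitrary.
\end{proof}

\section{Questions}\label{questions}

Our upper and lower bounds differ by factors $n^{o(1)}$, in the exponent for Theorem \ref{disks}. We do not know whether these factors are needed.

\begin{enumerate}
\item Is the volume of a configuration of $n$ skew lines always $O(n^{3/2})$?
\item Do $n$ independent random lines in $\R\P^3$ have volume $n^{3/2+o(1)}$ with high probability?
\item Does Theorem \ref{upper} hold for real rational knots of degree $n$ in $\R\P^3$?
\end{enumerate}

\end{document}
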